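\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks = true, linkcolor = blue, citecolor = blue]{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{prop}{section}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{ques}[prop]{Question}

\newcommand{\del}{\partial}
\newcommand{\N}{\nabla}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\bg}{\mathbf g}
\newcommand{\IP}[1]{\left<#1\right>}
\DeclareMathOperator{\Rc}{Rc}
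\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\allowdisplaybreaks

\begin{document}

\title[Universal dynamics of generalized Ricci flow]{Universal dynamics at singularities of generalized Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that finite time singularities of generalized Ricci flow exhibit arbitrary finite dimensional dynamics. After an arbitrarily small perturbation, every vector field on a closed manifold describes the flow, modulo diffeomorphisms and scaling, on a compact family of Type I solutions on some closed simply connected manifold. In particular singularities can be chaotic, with uncountably many blowup limits, none of which is a soliton. We also construct compact gradient shrinking solitons with nonzero torsion.
\end{abstract}


\maketitle

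\section{Introduction}

The analysis of Ricci flow rests on the principle that singularities become self-similar. Perelman's shrinking entropy \cite{Perelman} shows that the flow remains gradient-like after dividing by scaling. As a result every Type I singularity is modeled on a gradient shrinking soliton \cite{EMT, Naber}, which is unique when it is compact \cite{Ache}. It is a basic problem to decide how much of this survives for the \emph{generalized Ricci flow} of a metric $g$ and a closed three-form $H$,
\begin{align} \label{f:GRF}
\del_t g = -2 \Rc + \tfrac12 H^2, \qquad \del_t H = - d d^* H,
\end{align}
where $H^2(X,Y) = \sum_{k,l} H(X,e_k,e_l) H(Y,e_k,e_l)$ in an orthonormal frame. This system is the Ricci flow of generalized metrics on an exact Courant algebroid, and also the one-loop renormalization group flow of a sigma model with $B$-field (cf.\ \cite{GRFbook}). It is invariant under the scaling $(g,H,t) \mapsto (\lambda g, \lambda H, \lambda t)$.

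A large part of the Hamilton--Perelman theory has been carried over. Oliynyk, Suneeta and Woolgar \cite{OSW} showed that \eqref{f:GRF} is a gradient flow, and Streets found an expanding entropy \cite{Streetsexp} and a scalar curvature monotonicity \cite{Streetsscalar}. Streets, Strickland-Constable and Valach \cite{SSV} extended the gradient property and the scalar curvature monotonicity to general Courant algebroids. For many immortal homogeneous solutions, the blowdowns are known to be expanding solitons \cite{FLS}. What is missing is the shrinking entropy. The natural candidate is monotone only after a correction which requires an upper bound for the dilaton \cite{GRFbook, Streetsscalar}, and extending this part of the theory is one of the problems posed in \cite[\S 10]{SSV}. Li and Ye \cite{LiYe} found a singularity along which there is no such bound, but which is still modeled on a soliton, with underlying manifold $S^2 \times \R$.

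One might therefore hope that the singularities of \eqref{f:GRF} are governed by solitons, or at worst by a slightly larger class of models such as periodic ones. The purpose of this paper is to show that, in high dimensions, they are as complicated as arbitrary smooth dynamical systems.

\begin{thm} \label{t:main} Let $V$ be a smooth vector field on a closed manifold $\Sigma$, and fix an integer $r \geq 1$ and $\delta > 0$. There exist a $C^r$ vector field $V'$ with $\|V' - V\|_{C^r} < \delta$ and flow $\phi_s$, a constant $\tau > 0$, a closed simply connected manifold $P$, and a family $(g_p, H_p)_{p \in \Sigma}$ of smooth metrics and nonzero exact three-forms on $P$, continuous in the $C^\infty$ topology, such that:
\begin{enumerate}
\item Each $(g_p, H_p)$ is the time zero slice of a solution to \eqref{f:GRF} on $(-\infty,1)$, which at time $t$ is diffeomorphic to
\begin{align*}
(1-t) \left( g_{p(t)}, H_{p(t)} \right), \qquad p(t) = \phi_{-\tau \log (1-t)}(p).
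\end{align*}
\item No two of the pairs $(g_p, H_p)$ are related by a diffeomorphism and a scaling.
\end{enumerate}
\end{thm}

\noindent All of these solutions shrink to a point at $t=1$, at the Type I rate and without collapsing. As $H$ is exact, they are flows of generalized metrics on the standard Courant algebroid $TP \oplus T^*P$. The dimension of $P$ is large, and depends on $V$, $r$ and $\delta$.

Item (2) says that the dynamics is not a gauge artifact. Thus every structurally stable flow is orbit equivalent to the restriction of generalized Ricci flow, modulo diffeomorphisms and scaling, to an invariant set. Applying this to an Anosov flow gives the following.

\begin{cor} \label{c:chaos} There is a generalized Ricci flow on a closed simply connected manifold with a Type I singularity which has uncountably many blowup limits, distinct up to diffeomorphisms and parabolic rescaling. All of them are compact, none is a soliton, and rescaling acts on the set of limits with positive topological entropy.
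\end{cor}

The stationary points of our construction are also of interest. A \emph{gradient shrinking soliton} is a solution of
\begin{align} \label{f:soliton}
\Rc - \tfrac14 H^2 + \N^2 \psi = \tfrac12 g, \qquad d \left( d^* H + i_{\N \psi} H \right) = H.
\end{align}

\begin{thm} \label{t:soliton} The manifold $(\CP^2 \# \overline{\CP}{}^2) \times S^2 \times S^3$ admits infinitely many pairwise nonisomorphic gradient shrinking solitons with $H \not\equiv 0$.
\end{thm}

\noindent It is asserted in \cite[Theorem 1.1]{LiYe} that no such solitons exist on compact manifolds. The proof given there combines two different norms on differential forms, as we explain in Remark \ref{r:LiYe}.

Both theorems are proved by perturbing a product of Ricci solitons. The potential of the Koiso--Cao soliton $M$ is an eigenfunction of the weighted Laplacian, and its eigenvalue exactly cancels the instability of a positive Einstein manifold under scaling. Each Einstein factor attached to $M$ therefore contributes a neutral mode. A K\"ahler--Einstein factor contributes a second one from the $B$-field, and the two combine to a complex number solving $\dot\zeta = \zeta^2$ to leading order. We couple many such modes by twisting the factors slightly in a torus bundle. On a center manifold, the flow then reduces to an explicit quadratic system which we call a \emph{network} (Theorem \ref{t:reduction}). Networks are gradient systems for an \emph{indefinite} metric, the negative directions coming from the $B$-field. We show that they reproduce all indefinite gradient systems, and that these in turn reproduce all vector fields (Theorem \ref{t:networks}).

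Several ingredients have a history. Neutral modes obtained by warping one factor by an eigenfunction of another go back to Koiso \cite{Koiso82} (cf.\ also \cite{Kroncke, SunZhu}), and the Einstein torus bundles we use are due to Wang and Ziller \cite{WZ}. Realizing vector fields on center manifolds of parabolic equations is a method of Pol\'a\v cik \cite{Polacik}, and the use of a layer of fast auxiliary variables comes from neural networks (cf.\ Vakulenko \cite{Vakulenko}). In those works the coefficients of the equation are chosen freely, whereas here only the underlying manifold can be varied, as in the universality questions raised by Tao \cite{Tao}.

\section{The Koiso--Cao soliton} \label{s:KC}

In this section we establish the properties of the Koiso--Cao soliton which drive the construction. We determine the relevant eigenfunction and its third moment, describe the weighted harmonic two-forms, and show that the soliton is nondegenerate among invariant metrics. Throughout the paper the inner product on forms is the one for which $d^*$ is adjoint to $d$, so that $H^2(X,Y) = 2 \IP{i_X H, i_Y H}$.

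\subsection{Invariant tensors}

Let $M = \CP^2 \# \overline{\CP}{}^2$. By \cite{Cao, Koiso90} there is a $U(2)$-invariant K\"ahler structure $(g_0, J, \omega_0)$ on $M$ with $\Rc + \N^2 f = \frac12 g_0$, of the following form. There is a function $y \colon M \to [y_0,y_1] \subset (0,\infty)$ whose level sets are the orbits, $f = \kappa y$ with $\kappa \neq 0$, and away from the two critical spheres of $y$ one has
\begin{align*}
g_0 = \Theta(y)^{-1} dy^2 + \Theta(y) \vartheta^2 + y \check g, \qquad \omega_0 = dy \wedge \vartheta + y \check\omega, \qquad d \vartheta = \check\omega.
\end{align*}
Here $(\check g, \check\omega)$ is pulled back from a round sphere by the ruling $M \to \CP^1$, and $\Theta$ vanishes at the endpoints, with $\Theta'(y_0) = - \Theta'(y_1) > 0$. The field $\N f$ is real holomorphic. We write $\int \varphi$ for $\int_M \varphi\, e^{-f} dV$, and set
\begin{align*}
\Delta_f = \Delta - \N_{\N f}, \qquad d_f^* = d^* + i_{\N f}, \qquad \square_f = d d_f^* + d_f^* d = d d^* + d^* d + L_{\N f}.
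\end{align*}

We call a $U(2)$-invariant tensor \emph{even} or \emph{odd} according to whether complex conjugation preserves it or changes its sign. Thus $y$ and $g_0$ are even, while $\vartheta$ and $\omega_0$ are odd. The invariant functions are the smooth functions $\varphi$ of $y \in [y_0,y_1]$, and $e^{-f} dV$ pushes forward to a multiple of $y e^{-\kappa y} dy$. An even one-form is a multiple of $dy$, hence closed, hence of the form $d \varphi$. It follows that the odd one-forms are the forms $J d\varphi$, and the odd three-forms are the forms $d \varphi \wedge \omega_0$.

\subsection{Eigenfunctions and harmonic forms}

\begin{lemma} \label{l:eigen} Let $y_* = \frac12 (y_0 + y_1)$. The following hold:
\begin{enumerate}
\item $\Delta_f y = y_* - y$ and $\kappa > 0$.
\item The invariant eigenfunctions of $-\Delta_f$ with eigenvalue at most $1$ are the constants and the multiples of $y - y_*$.
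\item $\int (y - y_*)^3 > 0$.
\end{enumerate}
\end{lemma}
\begin{proof} On any shrinking soliton with our normalization $\Delta_f f + f$ is constant. Hence $\Delta_f y + y = \Theta' + (y^{-1} - \kappa) \Theta + y$ is constant, and averaging over the two endpoints shows that the constant is $y_*$. In particular $\int (y - y_*) = 0$. If $\kappa \leq 0$ the weight $w = y e^{-\kappa y}$ is strictly increasing, which contradicts this.

Next suppose $\Theta \varphi'' + (y_* - y) \varphi' = -\lambda \varphi$. Differentiating, and using $(w \Theta)' = (y_* - y) w$, gives $(w \Theta^2 \varphi'')' = (1 - \lambda) w \Theta \varphi'$. Therefore
\begin{align*}
(\lambda - 1) \int_{y_0}^{y_1} w \Theta (\varphi')^2 dy = \int_{y_0}^{y_1} w \Theta^2 (\varphi'')^2 dy,
\end{align*}
which gives item (2).

For item (3), put $t = y - y_*$ and $T = y_1 - y_*$. The odd part of $w$ as a function of $t$ is a positive multiple of $o(t) = (t - y_* \tanh \kappa t) \cosh \kappa t$. The first factor vanishes at $0$ and is strictly convex for $t > 0$, and $\int_0^T t\, o\, dt = 0$. So $o$ changes sign exactly once in $(0,T)$, from negative to positive, say at $t_1$. Then $\int_0^T t^3 o\, dt = \int_0^T t (t^2 - t_1^2)\, o\, dt > 0$, as claimed.
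\end{proof}

\begin{defn} Let $Y$ be the nonzero multiple of $y - y_*$ with $\int Y^3 = -2 \int Y^2$. Integrating by parts, we have
\begin{align} \label{f:Y}
\Delta_f Y = - Y, \qquad \int Y |dY|^2 = - \int Y^2.
\end{align}
The \emph{unweighted} mean $\bar Y$ of $Y$ is nonzero, since $\int_{y_0}^{y_1} (y - y_*) y\, dy > 0$.
\end{defn}

\begin{lemma} \label{l:harmonic} The quadratic form $\Omega \mapsto \int |\Omega|^2 Y$ takes both signs on the space of two-forms with $d \Omega = d_f^* \Omega = 0$. All such forms are odd.
\end{lemma}
\begin{proof} Given $\alpha(y)$, the form $\Omega = d(\alpha \vartheta) = \alpha' \omega_0 + (\alpha - y \alpha') \check\omega$ is smooth, closed and odd, and $|\Omega|^2 = (\alpha')^2 + (\alpha/y)^2$. The condition $d_f^* \Omega = 0$ is the Euler--Lagrange equation $(y e^{-\kappa y} \alpha')' = e^{-\kappa y} \alpha / y$. It has the solutions
\begin{align*}
\alpha_1 = \kappa + \frac1y, \qquad \alpha_2 = \frac{e^{\kappa y} - 1 - \kappa y}{y} = \sum_{k \geq 1} \frac{\kappa^{k+1} y^k}{(k+1)!}.
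\end{align*}
These span the space in question, as $b_2(M) = 2$. Since $\kappa > 0$, the function $|\Omega|^2$ is strictly decreasing in $y$ for $\alpha_1$ and strictly increasing for $\alpha_2$. As $\int (y - y_*) = 0$, the integral $\int |\Omega|^2 (y - y_*)$ is negative in the first case and positive in the second.
\end{proof}

\subsection{Nondegeneracy}

\begin{lemma} \label{l:threeforms} All eigenvalues of $\square_f$ on odd three-forms are greater than $1$.
\end{lemma}
\begin{proof} We have $L_{\N f} \omega_0 = d(\kappa \Theta \vartheta)$, and the Hodge Laplacian commutes with multiplication by $\omega_0$. Hence
\begin{align*}
\square_f (d \varphi \wedge \omega_0) = \left( \square_f d\varphi + \kappa \Theta y^{-1} d\varphi \right) \wedge \omega_0.
\end{align*}
By Lemma \ref{l:eigen}, $\square_f \geq 1$ on even one-forms and $\kappa \Theta > 0$ almost everywhere.
\end{proof}

Let $\cS = \Delta_L - L_{\N f} + 1$ act on symmetric two-tensors, where $\Delta_L = \Delta + \dots$ is the Lichnerowicz Laplacian. This is the usual stability operator $\Delta_f + 2 \operatorname{Rm}$, and it is self-adjoint for the weighted measure. Diffeomorphism invariance of the soliton equation gives the standard identity $\cS (L_X g_0) = L_{\Delta_f X + X/2}\, g_0$, and in particular
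\begin{align} \label{f:hessian}
\cS \N^2 \varphi = \N^2 (\Delta_f + 1) \varphi.
\end{align}

\begin{prop} \label{p:nondeg} The kernel of $\cS$ on even tensors is spanned by $\N^2 y$.
\end{prop}
\begin{proof} The tensor $\N^2 y$ is in the kernel by \eqref{f:hessian}. Since $g_0$ is K\"ahler and $\N f$ is holomorphic, $\cS$ preserves the splitting $k = k^+ + k^-$ into $J$-invariant and $J$-anti-invariant parts, so we may treat the two separately. We will use that if $(\Delta_f + 1) \varphi$ is affine in $y$ then so is $\varphi$, by Lemma \ref{l:eigen}.

First suppose $k = k^-$ is in the kernel. Then $k = \chi(y) (dy^2 - \Theta^2 \vartheta^2)$, and we claim that $\chi$ is smooth up to the endpoints. Let $w$ be a linear coordinate on a fiber of the ruling, centered on a critical sphere. By rotational symmetry, $k$ restricts to a smooth function of $|w|^2$ times $\re (\bar w^2 dw^2)$. The same is true of $dy^2 - \Theta^2 \vartheta^2$, with a nonvanishing factor, and the claim follows. Solving $\varphi'' = 2\chi$ we get $k = (\N^2 \varphi)^-$. By \eqref{f:hessian}, $(\Delta_f + 1) \varphi$ is affine. Hence so is $\varphi$, and $k = 0$.

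Now suppose $k = k^+$ is in the kernel. The odd form $\beta = k(J \cdot, \cdot)$ satisfies $\square_f \beta = \beta$. By Lemma \ref{l:threeforms} we have $d \beta = 0$, so $\beta = d d_f^* \beta$ is the differential of an odd one-form. Thus $k = (\N^2 \varphi)^+$ for some invariant $\varphi$. Taking the trace in \eqref{f:hessian} shows that $(\Delta_f + 1)\varphi$ is harmonic, hence constant. So $\varphi$ is affine and $k$ is a multiple of $\N^2 y$.
\end{proof}

\section{Generalized Ricci flow on torus bundles} \label{s:ansatz}

In this section we reduce generalized Ricci flow on certain torus bundles to a parabolic system on $M$. The topology of the bundle enters this system only through its coefficients, which can then be treated as continuous parameters. We work with the \emph{normalized flow}
\begin{align} \label{f:NGRF}
\del_s \bg = -2 \Rc + \tfrac12 H^2 + \bg, \qquad \del_s H = - d d^* H + H,
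\end{align}
whose solutions give solutions $(1-t)(\bg, H)_{s = -\log(1-t)}$ of \eqref{f:GRF}.

\subsection{The reduced system}

Fix a finite set $\cI = \cA \sqcup \cJ$ and integers $m_i \geq 1$ for $i \in \cI$. Indices $a, b$ will range over $\cA$, and $j$ over $\cJ$. Let $(\gamma_i, \omega_i)$ be the Fubini--Study structure on $\CP^{m_i}$ with $\Rc = \frac12 \gamma_i$, and put $Z = \prod_i \CP^{m_i}$. Fix vectors $q_j \in \R^{\cA}$ and weighted harmonic two-forms $\Omega = (\Omega^a)$ on $M$. Given real parameters $\mu, \nu$, let $Q_a$ be the standard basis of $\R^{\cA}$, let $Q_j = \mu q_j$, and consider the $\R^{\cA}$-valued two-form
\begin{align} \label{f:curvature}
\nu \Omega + \sum_i \omega_i Q_i
\end{align}
on $M \times Z$. Suppose that the data are \emph{rational}, meaning that $\mu, \nu, q_j^a \in \Q$ and $[\Omega^a] \in \pi H^2(M;\Q)$. Then the periods of \eqref{f:curvature} form a lattice $\Gamma \subset \R^{\cA}$, and \eqref{f:curvature} is the curvature of a connection $\eta_0$ on a principal $\R^{\cA}/\Gamma$-bundle $P \to M \times Z$. The manifold $P$ is simply connected, since the base is simply connected and its second homotopy group surjects onto $\Gamma$.

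We consider pairs on $P$ of the form
\begin{align} \label{f:ansatz}
\bg = g + \sum_i x_i \gamma_i + G_{ab}\, \eta^a \eta^b, \qquad H = h_0 + \sum_i h_i \wedge \omega_i, \qquad \eta = \eta_0 + A.
\end{align}
The unknown $U = (g, x_i, G, A, h_0, h_i)$ consists of invariant tensors on $M$: an even metric $g$, positive functions $x_i$, a positive definite matrix of functions $G$, odd one-forms $A^a$, an odd three-form $h_0$, and even one-forms $h_i$. By \S \ref{s:KC}, any such $H$ is exact. We set $F = \nu \Omega + dA$ and
\begin{align*}
K^{ab} = \IP{F^a, F^b} + \sum_i \frac{m_i}{x_i^2} Q_i^a Q_i^b, \qquad \sigma^a = F^a \lrcorner\, h_0 + \sum_i \frac{m_i}{x_i^2} Q_i^a h_i,
\end{align*}
where $F^a \lrcorner$ is the adjoint of $F^a \wedge$. Here and in the next lemma, norms and operators are those of $g$.

\begin{lemma} \label{l:system} Let $\rho = \sum_i m_i \log x_i + \frac12 \log \det G$. A family \eqref{f:ansatz} solves \eqref{f:NGRF}, with $-L_{\N \rho}(\bg, H)$ added to the right hand side, if and only if
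\begin{gather} \label{f:system}
\begin{split}
\del_s g =&\ -2 \Rc + g + \sum_i \frac{m_i}{x_i^2} (dx_i \otimes dx_i + h_i \otimes h_i) + \tfrac12 \tr (G^{-1} dG \otimes G^{-1} dG)\\
&\ + G_{ab} \IP{i_{\cdot} F^a, i_{\cdot} F^b} + \tfrac12 h_0^2,\\
\del_s x_i =&\ \Delta x_i - x_i^{-1} \left( |dx_i|^2 - |h_i|^2 \right) + x_i - 1 + x_i^{-1} G(Q_i,Q_i),\\
\del_s G =&\ \Delta G - \N^k G\, G^{-1} \N_k G + G - G K G,\\
\del_s A =&\ - G^{-1} d^* (G F),\\
\del_s h_0 =&\ - d d^* h_0 + h_0 - G_{ab}\, \sigma^a \wedge F^b,\\
\del_s h_i =&\ d \left( \divg h_i - 2 \IP{d \log x_i, h_i} \right) + h_i - G(\sigma, Q_i).
\end{split}
\end{gather}
\end{lemma}
\begin{proof} Let $\mathsf R = 2 \Rc_{\bg} + L_{\N \rho} \bg$. We apply the standard formulas for the Ricci tensor of a torus bundle \cite[\S 4]{Lott} and of a warped product \cite[Chapter 9]{Besse}, noting $|\omega_i|^2 = m_i x_i^{-2}$. The Lie derivative cancels all terms involving the volume $e^{\rho}$ of the fibers of $P \to M$, leaving
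\begin{align*}
\mathsf R|_{TM} =&\ 2 \Rc - \sum_i \frac{m_i}{x_i^2} dx_i \otimes dx_i - \tfrac12 \tr (G^{-1} dG \otimes G^{-1} dG) - G_{ab} \IP{i_{\cdot} F^a, i_{\cdot} F^b},\\
\mathsf R|_{T \CP^{m_i}} =&\ \left( 1 - x_i^{-1} G(Q_i,Q_i) - x_i \Delta \log x_i \right) \gamma_i,\\
\mathsf R(\xi_a, \xi_b) =&\ \left( GKG - \Delta G + \N^k G\, G^{-1} \N_k G \right)_{ab}, \qquad \mathsf R(\xi_a, \cdot)|_{TM} = d^* (G_{ab} F^b).
\end{align*}
Here $\xi_a$ are the generators of the torus action. The remaining components vanish, because a function on $M$ times $\omega_i$ is coclosed on $M \times Z$. Furthermore
\begin{align} \label{f:Hsquared}
H^2 = h_0^2 + 2 \sum_i \left( m_i x_i^{-2} h_i \otimes h_i + x_i^{-1} |h_i|^2 \gamma_i \right).
\end{align}
This gives the first four equations.

The operator $d^* + i_{\N \rho}$ is the adjoint of $d$ for the measure $e^{-\rho} dV_{\bg}$, which is $dV_g$ times a fixed measure on the fibers of $P \to M$. A torus-invariant two-form can be written $\beta + \alpha_a \wedge \eta^a + \varphi_{ab} \eta^a \wedge \eta^b$ with coefficients on $M \times Z$, and the horizontal part of its differential is $d \beta - \alpha_a \wedge d \eta^a$. Pairing this with $H$ and integrating by parts gives
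\begin{align*}
(d^* + i_{\N \rho}) H = d^* h_0 - \sum_i x_i^2 \divg (x_i^{-2} h_i)\, \omega_i - G_{ab}\, \sigma^a \wedge \eta^b.
\end{align*}
The one-forms $G_{ab} \sigma^a$ are even, hence closed. Applying $-d$ gives the last two equations.
\end{proof}

The system \eqref{f:system} makes sense for all real $\mu, \nu$. To fix the gauge we use the vector field
\begin{align*}
W(g) = \tr_g (\N^g - \N^{g_0}) - \N f - \left( \int \IP{g - g_0, \N^2 y} \right) \N y,
\end{align*}
where the last two terms are computed using $g_0$. The first term is DeTurck's, and the last will remove the kernel found in Proposition \ref{p:nondeg}. Adding the Lie derivative along the horizontal lift of $W$ amounts to adding $i_W F$ to the equation for $A$, and $L_W$ of the unknown to each of the others. We write the resulting system as
\begin{align} \label{f:gauged}
\del_s U = \mathcal F(U, \mu, \nu).
\end{align}
For rational data, its solutions give solutions of \eqref{f:NGRF} after pulling back by diffeomorphisms of $P$.

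\subsection{Einstein fibers}

Suppose $\nu = 0$, $g = g_0$, $A = h_0 = h_i = 0$, and that $x_i$ and $G$ are constant on $M$. Then \eqref{f:gauged} becomes the ordinary differential equation
\begin{align} \label{f:ODE}
\dot x_i = x_i - 1 + x_i^{-1} G(Q_i,Q_i), \qquad \dot G = G - \sum_i G e_i \otimes G e_i, \qquad e_i := \frac{\sqrt{m_i}}{x_i} Q_i.
\end{align}
For $\mu = 0$ it has the stationary point
\begin{align*}
x_j^0 = 1, \qquad x_a^0 = \frac{m_a}{m_a + 1}, \qquad G^0 = \diag \left( \frac{m_a}{(m_a+1)^2} \right),
\end{align*}
which is the Einstein product $\prod_a S^{2m_a + 1} \times \prod_j \CP^{m_j}$. We denote the dimensions of its factors by $n_i$, and introduce coupling constants $k_{aj}$:
\begin{align} \label{f:nk}
n_a = 2 m_a + 1, \qquad n_j = 2 m_j, \qquad k_{aj} = 2 m_j G^0_{aa} (q_j^a)^2.
\end{align}
For a variation $(\delta x, \delta G)$ we write $p_i = \delta x_i / x_i$.

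\begin{lemma} \label{l:fiber} For small $\mu$ this stationary point extends to a smooth family $(x^\mu, G^\mu)$. The linearization $D_\mu$ of \eqref{f:ODE} at $(x^\mu, G^\mu)$ has the following properties:
\begin{enumerate}
\item $D_0$ is diagonalizable, and its eigenvalues are $1$ or negative. The eigenspace $\mathcal E_0$ for $1$ consists of the rescalings of the factors. The spectral projection of a variation onto $\mathcal E_0$ rescales the factors by $p_j$ and by $(2 m_a p_a + \delta G_{aa}/G_{aa})/n_a$.
\item Let $\mathcal E_\mu$ be the spectral subspace for the eigenvalues near $1$, with coordinates $p_i$. On it $D_\mu = 1 + \mu^2 \mathsf L + O(\mu^3)$, where
\begin{align*}
n_a (\mathsf L p)_a = \sum_j k_{aj} (p_j - p_a), \qquad n_j (\mathsf L p)_j = \sum_a k_{aj} (p_a - p_j).
\end{align*}
\end{enumerate}
Moreover the matrix $\Pi_{ik} = G^\mu(e_i, e_k)$ is a projection of rank $|\cA|$.
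\end{lemma}
\begin{proof} At any stationary point $\sum_i e_i \otimes e_i = G^{-1}$. So $\Pi$ is a symmetric projection of rank $|\cA|$, and in particular $\sum_k \Pi_{ik}^2 = \Pi_{ii}$. Also $x_i^{-1} = 1 + \Pi_{ii}/m_i$. With $E_i = G e_i \otimes G e_i$, the linearized equations are therefore
\begin{align} \label{f:linODE}
m_i \dot p_i = (m_i - \Pi_{ii}) p_i + \delta G(e_i,e_i), \qquad \delta \dot G = - \delta G + 2 \sum_k p_k E_k.
\end{align}
For $\mu = 0$ this acts by $1$ on $p_j$, by $-1$ on the off-diagonal entries of $\delta G$, and by
\begin{align*}
\begin{pmatrix} 1 - 1/m_a & 1/m_a \\ 2 & -1 \end{pmatrix}
\end{align*}
on $(p_a, \delta G_{aa}/G_{aa})$. This matrix has eigenvalues $1$ and $-1 - 1/m_a$, and its right and left eigenvectors for $1$ are $(1,1)$ and $(2m_a, 1)$. This proves item (1), and the implicit function theorem gives $(x^\mu, G^\mu)$.

For item (2) write $\delta G = \sum_k p_k E_k + S$. By \eqref{f:linODE}, the operator $D_\mu - 1$ sends $(p,S)$ to $(p',S')$, where
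\begin{align*}
m_i p_i' = \sum_k \Pi_{ik}^2 (p_k - p_i) + S(e_i,e_i), \qquad S' = -2 S - \sum_k p_k' E_k.
\end{align*}
On $\mathcal E_\mu$ the component $S$ is a linear function of $p$, and $p' = T p$ with $T = O(\mu)$. The second equation gives $S = - \sum_k ((2+T)^{-1} T p)_k E_k$, and so the first becomes
\begin{align*}
m_i (Tp)_i + \sum_k \Pi_{ik}^2 \left( (2+T)^{-1} T p \right)_k = \sum_k \Pi_{ik}^2 (p_k - p_i).
\end{align*}
The left side is $(\diag(n_i/2) + O(\mu)) T p$. Since \eqref{f:ODE} depends only on $\mu^2$, we have $\Pi_{ab} = \delta_{ab} + O(\mu^2)$ and $\Pi_{jj'} = O(\mu^2)$, while $2\Pi_{aj}^2 = \mu^2 k_{aj} + O(\mu^3)$. The result follows.
\end{proof}

We let $U_\mu = (g_0, x^\mu, G^\mu, 0, 0, 0)$, so that $\mathcal F(U_\mu, \mu, 0) = 0$.

\section{Reduction to networks} \label{s:reduction}

In this section we show that the slow dynamics of \eqref{f:gauged} near $U_0$ is an explicit quadratic system. We then recover the relevant coordinates of this system from diffeomorphism invariants of $(\bg, H)$.

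\subsection{Networks}

\begin{defn} \label{d:network} A \emph{network} consists of a finite set of vertices $\cI = \cA \sqcup \cJ$, weights $n_i > 0$, couplings $k_{aj} \geq 0$ and sources $c_a \in \R$. We identify it with the following system for $z = (v, \zeta) \in \R^{\cA} \times \C^{\cJ}$, where $\zeta_j = u_j + \sqrt{-1}\, b_j$:
\begin{align} \label{f:network}
\dot v_a = v_a^2 + c_a + \sum_j \frac{k_{aj}}{n_a} (u_j - v_a), \qquad \dot\zeta_j = \zeta_j^2 + \sum_a \frac{k_{aj}}{n_j} (v_a - u_j).
\end{align}
A network is \emph{geometric} if there are integers $m_i \geq 1$ and rational data $q_j, \Omega$ such that \eqref{f:nk} holds and
\begin{align} \label{f:source}
c_a = - \frac{G^0_{aa}}{n_a} \frac{\int |\Omega^a|^2 Y}{\int Y^2}.
\end{align}
It is \emph{separated} if moreover the sums $\sum_{i \in I} 2 m_i$, for distinct subsets $I \subset \cI$, differ by more than $4 + |\cA|$.
\end{defn}

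\begin{lemma} \label{l:dense} The vector field of any network is a locally smooth limit of those of separated geometric networks with the same vertices.
\end{lemma}
\begin{proof} Perturb the weights so that their subset sums are distinct. The system is unchanged if all $n_i$ and $k_{aj}$ are multiplied by a large constant. We may then round the $n_i$ to integers of the right parity with small relative error, and these are separated. Finally, rational data give a dense set of couplings $k_{aj} \geq 0$ and, by Lemma \ref{l:harmonic}, a dense set of sources $c_a \in \R$.
\end{proof}

\subsection{The center manifold}

Given $z = (v,\zeta)$, let $\hat z$ denote the variation of $U_0$ whose nonzero components are
\begin{align} \label{f:modes}
\delta x_a = v_a x_a^0 Y, \qquad \delta G_{aa} = v_a G^0_{aa} Y, \qquad \delta x_j = u_j Y, \qquad \delta h_j = b_j\, dY.
\end{align}
We measure the unknown $U$ in the Sobolev space $W^{6,2}(M)$.

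\begin{thm} \label{t:reduction} Let $X$ be the vector field of a geometric network, $B \subset \R^{\cA} \times \C^{\cJ}$ a closed ball, and $r \geq 1$. For small $\mu > 0$ there exist a $C^r$ vector field $X_\mu$ and a $C^r$ map $z \mapsto U_{\mu,z}$ on $B$ such that:
\begin{enumerate}
\item As $\mu \to 0$ one has $X_\mu \to X$ and $\mu^{-2} (U_{\mu,z} - U_\mu) \to \hat z$ in $C^r(B)$.
\item If $z \colon \R \to B$ is an orbit of $X_\mu$, then $s \mapsto U_{\mu, z(\mu^2 s)}$ is a smooth solution of \eqref{f:gauged} with $\nu = \mu^2$. It obeys $C^\infty$ bounds independent of $s$ and of the orbit.
\end{enumerate}
\end{thm}

We use the center manifold theorem in the following form (cf.\ \cite{Mielke}, \cite[Chapter 2]{HI}). Let $\mathbb L$ be a self-adjoint operator with compact resolvent on a Hilbert space $\mathcal X$, with domain $\mathcal Z$ and kernel $E$. Let $R \colon \mathcal Z \to \mathcal X$ be smooth near $0$, with $R(0) = 0$ and $dR(0) = 0$. Then for each $k$ there is a $C^k$ map $\Xi$ from a neighborhood of $0$ in $E$ to $\mathcal Z \cap E^\perp$, with $\Xi(0) = 0$ and $d\Xi(0) = 0$, such that $e + \Xi(e)$ solves $\dot w = \mathbb L w + R(w)$ whenever $e$ is a small solution of $\dot e = \operatorname{pr}_E R(e + \Xi(e))$. The graph of $\Xi$ contains all small stationary solutions, and $\Xi$ can be chosen to commute with a given orthogonal symmetry of the equation.

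\begin{proof}[Proof of Theorem \ref{t:reduction}] By \eqref{f:system}, the linearization $\mathbb L_\mu$ of $\mathcal F(\cdot,\mu,0)$ at $U_\mu$ is block diagonal. It acts on the components of $U$ as follows:
\begin{align*}
g &: \ \cS - 2 \left( \textstyle\int \IP{\,\cdot\,, \N^2 y} \right) \N^2 y, & A &: \ -\square_f, & h_0 &: \ 1 - \square_f,\\
(x,G) &: \ \Delta_f + D_\mu, & (h_i) &: \ 1 - \square_f - \hat\Pi_\mu.
\end{align*}
Here $(\hat\Pi_\mu)_{ik} = m_k x_k^{-2} G(Q_i,Q_k)$ is conjugate to the projection $\Pi$. The three blocks in the first row are invertible, by Proposition \ref{p:nondeg}, the vanishing of $b_1(M)$, and Lemma \ref{l:threeforms}. Applying Lemmas \ref{l:eigen} and \ref{l:fiber} to the second row, we see that the spectral subspace of $\mathbb L_\mu$ for the eigenvalues near $0$ is
\begin{align} \label{f:slow}
(Y \otimes \mathcal E_\mu) \oplus (dY \otimes \ker \hat\Pi_\mu), \qquad \text{on which} \qquad \mathbb L_\mu = (D_\mu - 1) \oplus 0.
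\end{align}
In particular $\ker \mathbb L_0$ consists of the variations \eqref{f:modes}.

Choose inner products in which $D_0$ and $\hat\Pi_0$ are symmetric. Then $\mathbb L_0$ is self-adjoint with compact resolvent on weighted $L^2$. The same then holds on $W^{4,2}$, equipped with the graph norm of $\mathbb L_0^2$, where the domain is $W^{6,2}$. Since $\dim M = 4$, the map $\mathcal F$ is smooth from $W^{6,2}$ to $W^{4,2}$. We take $(U - U_\mu, \mu, \nu)$ as the unknown, with $\dot\mu = \dot\nu = 0$. There are no terms linear in the parameters, because $\mathcal F(U_\mu,\mu,0) = 0$ and $d_f^* \Omega = 0$. The center manifold theorem, with $k$ large, gives a locally invariant manifold
\begin{align*}
U = U_\mu + \hat z + \Xi(z,\mu,\nu), \qquad \text{on which} \qquad \dot z = \tilde X(z,\mu,\nu).
\end{align*}
Assign degrees $2, 1, 2$ to $z, \mu, \nu$. We compute the Taylor expansion of $\tilde X$ up to degree four.

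First, since $U_\mu$ is stationary, $\Xi(0,\mu,0) = 0$ and $\tilde X(0,\mu,0) = 0$. Also \eqref{f:gauged} is invariant under changing the signs of $A$, $h_0$ and $\nu$ together, so $\tilde X$ is even in $\nu$. It remains to find the terms linear in $z$, the term quadratic in $z$, and the coefficient of $\nu^2$.

For fixed $\mu$ and $\nu = 0$, the tangent space of the invariant manifold at $U_\mu$ is preserved by $\mathbb L_\mu$, and the restriction is conjugate to $\del_z \tilde X(0,\mu,0) = O(\mu)$. So this tangent space is \eqref{f:slow}, and the conjugating map is $1 + O(\mu)$ in the natural coordinates. By Lemma \ref{l:fiber}, $\del_z \tilde X(0,\mu,0)$ is $\mu^2$ times the linear part of \eqref{f:network}, up to $O(\mu^3)$.

Since $d\Xi(0) = 0$, the other two terms are found by projecting the quadratic part of $\mathcal F(U_0 + \hat z, 0, \nu)$ onto $\ker \mathbb L_0$. For $\mu = 0$ the right side of \eqref{f:ODE} is affine along rescalings of the factors, so it makes no contribution. The components which survive the projection are
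\begin{align*}
x_a &: \ - x_a^0 v_a^2 |dY|^2, & G_{aa} &: \ - G^0_{aa} v_a^2 |dY|^2 - \nu^2 (G^0_{aa})^2 |\Omega^a|^2,\\
x_j &: \ - (u_j^2 - b_j^2) |dY|^2, & h_j &: \ - 2 u_j b_j\, d |dY|^2.
\end{align*}
By \eqref{f:Y}, the projection of $-|dY|^2$ onto $\R Y$ is $Y$. Using Lemma \ref{l:fiber}(1) and \eqref{f:source}, we obtain the terms $v_a^2 + \nu^2 c_a$ and $\zeta_j^2$.

It follows from Taylor's theorem that item (1) holds for
\begin{align*}
X_\mu(z) = \mu^{-4} \tilde X(\mu^2 z, \mu, \mu^2), \qquad U_{\mu,z} = U_\mu + \mu^2 \hat z + \Xi(\mu^2 z, \mu, \mu^2).
\end{align*}
The solutions in item (2) exist for all time and are bounded in $W^{6,2} \subset C^{3,\alpha}$. The equations for $g, x, G$ are strictly parabolic with scalar symbol, and are coupled only in lower order terms. Since $d^* A = 0$ and $d h_0 = d h_i = 0$ by symmetry, the remaining equations are heat equations for the Hodge Laplacian of $g$. Applying interior Schauder estimates to the two groups in turn gives the $C^\infty$ bounds.
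\end{proof}

\subsection{Diffeomorphism invariants}

Let $\mathsf I(v,\zeta) = (u_j, b_j^2)_{j \in \cJ}$.

\begin{prop} \label{p:invariants} Suppose the network in Theorem \ref{t:reduction} is separated and $\mu$ is rational. There are maps $\mathsf I_\mu$, converging to $\mathsf I$ in $C^1(B)$, such that $\mathsf I_\mu(z) = \mathsf I_\mu(z')$ whenever the pairs $(\bg,H)$ defined by $U_{\mu,z}$ and $U_{\mu,z'}$ differ by a diffeomorphism of $P$.
\end{prop}
\begin{proof} By the proof of Lemma \ref{l:system}, the endomorphisms $2\Rc_{\bg}$ and $\frac12 H^2$ act on the horizontal lift of $T \CP^{m_i}$ by the scalars
\begin{align*}
\lambda_i = x_i^{-1} - x_i^{-2} G(Q_i,Q_i) - \Delta_{\bg} \log x_i, \qquad \lambda_i' = x_i^{-2} |h_i|^2.
\end{align*}
At any point, an eigenvalue $\lambda$ of $2\Rc_{\bg}$ has multiplicity $\sum_{\lambda_i = \lambda} 2 m_i + e$, where $0 \leq e \leq 4 + |\cA|$. By separation, the multiplicity determines the set $\{i : \lambda_i = \lambda\}$. Thus each function $\lambda_i$ is determined by the pointwise spectrum of $\Rc_{\bg}$, and likewise $\lambda_i'$ by that of $H^2$. Their means $\bar\lambda_i, \bar\lambda_i'$ over $(P, \bg)$ therefore agree for diffeomorphic pairs. The Laplacian does not contribute to the mean, and $x_j^{-1} - x_j^{-2} G(Q_j,Q_j) = 1$ at $U_\mu$. So by Theorem \ref{t:reduction}(1),
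\begin{align*}
\mu^{-2} (\bar\lambda_j - 1) \to - \bar Y u_j, \qquad \mu^{-4} \bar\lambda_j' \to \overline{|dY|^2}\, b_j^2
\end{align*}
in $C^1(B)$. Both constants are nonzero, and dividing by them defines $\mathsf I_\mu$.
\end{proof}

\section{Universality of networks} \label{s:networks}

In this section, which concerns only ordinary differential equations, we show that networks reproduce any vector field. We pass from $V$ to a network in several steps, each time exhibiting the previous system as the slow dynamics of the next. We fix $\Sigma$, $V$, $r$ and $\delta$ throughout.

\subsection{Persistence}

A compact invariant $C^r$ submanifold $\Lambda$ of a flow $\varphi_s$ is \emph{$r$-normally hyperbolic} if the ambient tangent bundle has an invariant splitting $T\Lambda \oplus E^- \oplus E^+$ along $\Lambda$, and there are constants $C$ and $\beta > r \alpha \geq 0$ such that $\|d\varphi_{\pm s}|_{T \Lambda}\| \leq C e^{\alpha s}$ and $\|d\varphi_{\mp s}|_{E^\pm}\| \leq C e^{-\beta s}$ for $s \geq 0$.

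\begin{defn} Let $X$ be a vector field on an open subset of Euclidean space, and let $\varpi$ be a smooth map from an open subset of its domain to $\Sigma$. We say that $X$ \emph{realizes $V$ through $\varpi$} if it has an $r$-normally hyperbolic invariant manifold $\Lambda$ such that $\varpi \colon \Lambda \to \Sigma$ is a diffeomorphism and $\|\varpi_* (X|_\Lambda) - V\|_{C^r} < \delta$.
\end{defn}

\begin{lemma} \label{l:persist} Suppose the smooth system $\dot p = X(p)$ realizes $V$ through $\varpi$.
\begin{enumerate}
\item Every vector field sufficiently $C^r$-close to $X$ near $\Lambda$ realizes $V$ through $\varpi$, on an invariant manifold $C^r$-close to $\Lambda$.
\item Consider a smooth system
\begin{align*}
\dot p = X_1(p,w,\eps), \qquad \eps \dot w = X_2(p,w,\eps).
\end{align*}
Suppose that for $\eps = 0$, along a smooth graph $w = w_0(p)$, one has $X_1 = X$ and $X_2 = 0$, and $\del_w X_2$ has no eigenvalues on the imaginary axis. Then for small $\eps > 0$ this system realizes $V$ through $(p,w) \mapsto \varpi(p)$.
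\end{enumerate}
\end{lemma}
\begin{proof} By \cite[Theorem 4.1]{HPS}, a $C^r$-small perturbation of the flow has an $r$-normally hyperbolic invariant manifold $C^r$-close to $\Lambda$. This gives item (1). In item (2), Fenichel's theorem \cite[Theorem 9.1]{Fenichel} gives locally invariant graphs $w = w_\eps(p)$ over a neighborhood of $\Lambda$, converging to $w_0$ in any given $C^k$ norm. Their normal directions split into parts contracted and expanded at rates of order $1/\eps$. Item (1) applies to the field $X_1(p, w_\eps(p), \eps)$. As the rates along the graph stay bounded, the resulting invariant manifold is $r$-normally hyperbolic in the whole space for small $\eps$.
\end{proof}

\subsection{Indefinite gradient systems}

\begin{lemma} \label{l:pseudo} There are a pseudo-Riemannian metric $\gamma$ and a function $\Phi$ on an open set $O \subset \R^D$ such that the gradient $\N^\gamma \Phi$ realizes $V$.
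\end{lemma}
\begin{proof} Choose a smooth $V_1$ within $\delta$ of $V$ which has finitely many zeros, each with simple nonresonant eigenvalues. By Sternberg's theorem \cite{Sternberg}, $V_1$ is linear in suitable smooth coordinates near each zero. Embed $\Sigma$ in some $\R^{2d}$ and identify a neighborhood $O_1$ with the normal bundle. Choose a metric connection on this bundle which is flat near the zeros. Let $X_1$ be the horizontal lift of $V_1$ minus $C$ times the radial field, where $C$ is so large that $\Sigma$ is $r$-normally hyperbolic.

Near each zero, $X_1$ is a direct sum of equations $\dot x = \lambda x$ with $x$ real or complex. In the real case this is the gradient of $\pm \frac12 \lambda x^2$ for $\pm dx^2$, and in the complex case of $\frac12 \re (\lambda x^2)$ for $\re (dx^2)$. The number of real summands is even, so we can choose the signs to get signature $(d,d)$. The space of quadratic forms of this signature is connected, so the local metrics can be interpolated to one fixed constant form. Hence there are a pseudo-Riemannian metric $\gamma_1$ and a function $\Phi_1$ on $O_1$ such that $d\Phi_1 - \gamma_1(X_1,\cdot)$ vanishes near the zeros of $X_1$.

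We remove this defect using the following observation. If a one-form $\theta$ vanishes near the zeros of a vector field $X$, then
\begin{align} \label{f:alphabeta}
\theta = \alpha(X) \beta + \beta(X) \alpha
\end{align}
for one-forms $\alpha, \beta$ vanishing near those zeros, with $\alpha = 0$ wherever $\theta = 0$. Indeed, choose $\beta$ with $\beta(X) = 1$ on the support of $\theta$, and put $\alpha = \theta - \frac12 \theta(X) \beta$.

Apply this to $X_1$ and $d\Phi_1 - \gamma_1(X_1,\cdot)$. On $O_1 \times \R^2$ define
\begin{align*}
X &= X_1 - C w_1 \del_{w_1} - C w_2 \del_{w_2}, \qquad \gamma_2 = \gamma_1 + 2 (dw_1 + \alpha)(dw_2 + \beta),\\
\Phi &= \Phi_1 + w_1 \beta(X_1) + w_2 \alpha(X_1) - C w_1 w_2,
\end{align*}
where $2 \alpha \beta = \alpha \otimes \beta + \beta \otimes \alpha$. The tensor $\gamma_2$ is nondegenerate, and \eqref{f:alphabeta} gives
\begin{align*}
d\Phi - \gamma_2(X,\cdot) = w_1 \left( d (\beta(X_1)) + C \beta \right) + w_2 \left( d (\alpha(X_1)) + C \alpha \right).
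\end{align*}
This vanishes near the zeros of $X$, and also along $O_1 \times \{0\}$. Apply \eqref{f:alphabeta} again to obtain $\alpha', \beta'$, and let $\gamma = \gamma_2 + 2 \alpha' \beta'$. Then $\gamma(X,\cdot) = d\Phi$, and $\gamma = \gamma_2$ along $O_1 \times \{0\}$. So $\gamma$ is nondegenerate on a neighborhood $O$ of $\Sigma$, and $X$ realizes $V$ through the projection to $\Sigma$.
\end{proof}

\begin{lemma} \label{l:flat} For some $N \geq 1$ and some smooth function $\Phi$ on $\R^N \times \R^N$, the system
\begin{align} \label{f:flat}
\dot\xi_+ = \N_1 \Phi(\xi_+,\xi_-), \qquad \dot\xi_- = - \N_2 \Phi(\xi_+,\xi_-)
\end{align}
realizes $V$. Here $\N_1, \N_2$ are the Euclidean gradients in the two arguments.
\end{lemma}
\begin{proof} Let $\gamma$ and $\Phi_0$ be given by Lemma \ref{l:pseudo}. Isometric embeddings into indefinite flat spaces exist in general \cite{Greene}, and here one is provided by the identity
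\begin{align*}
\gamma_{kl}\, dx^k dx^l = d(\gamma_{kl} x^k)\, dx^l - \tfrac12\, d\gamma_{kl}\, d(x^k x^l).
\end{align*}
It gives an embedding $\iota \colon O \to \R^{N,N}$ with $\iota^* \IP{\cdot,\cdot} = \gamma$, whose image is a graph over the coordinates $x^l$. As $\gamma$ is nondegenerate, the orthogonal bundle is complementary to the tangent bundle, and it is trivial because the image is a graph. So near $\iota(\Lambda)$ points can be written uniquely as $\iota(x) + w$ with $w$ normal, and $(x,w)$ are coordinates.

The gradient of $\frac12 \IP{w,w}$ is the radial field $w$, since $\IP{w, dw} = \IP{w, d(\iota + w)}$. Along $w = 0$ the gradient of $\Phi_0(x)$ is $\iota_* \N^\gamma \Phi_0$. Therefore the gradient system of $\Phi = \Phi_0(x) - \IP{w,w}/2\eps$ has the form in Lemma \ref{l:persist}(2), with fast equation $\eps \dot w = - w + O(\eps)$. We fix a small $\eps$ and cut off $\Phi$ away from the invariant manifold.
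\end{proof}

\begin{lemma} \label{l:potential} For some finite set $\cJ$, weights $n_j > 0$ and smooth function $\Psi$ on $\R^{\cJ}$, the system
\begin{align} \label{f:potential}
\dot u_j = n_j^{-1} \del_j \Psi(u) - b_j^2, \qquad \dot b_j = 2 u_j b_j
\end{align}
realizes $V$. It does so through a smooth function of $(u_j, b_j^2)_{j \in \cJ}$, on whose domain some $b_j$ is positive.
\end{lemma}
\begin{proof} Let $\Phi$ be given by Lemma \ref{l:flat}. Take three groups of $N$ variables $(u,b)$, $(u',b')$, $(u'',b'')$, with weights $1$, $\eps$, $\eps^{-1}$ respectively. Operating componentwise, and restricting to $b'' > 0$, introduce coordinates by
\begin{align*}
u = \xi_+ - \eps^{-1}, \qquad u' = w_1 - \eps^{-1}, \qquad u'' = \eps w_2, \qquad (b'')^2 = \xi_- + (4\eps)^{-1}.
\end{align*}
Let $\Psi = \Phi(\xi_+, w_1) + \IP{w_2, w_1 + (4\eps)^{-1}}$, with the Euclidean inner product. Then \eqref{f:potential} reads
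\begin{align*}
\dot\xi_+ &= \N_1 \Phi(\xi_+,w_1) - b^2, & \dot\xi_- &= w_2 (1 + 4 \eps \xi_-),\\
\eps \dot w_1 &= \N_2 \Phi(\xi_+,w_1) + w_2 - \eps (b')^2, & \eps \dot w_2 &= w_1 - \xi_-,\\
\eps \dot b &= -2 (1 - \eps \xi_+) b, & \eps \dot b' &= -2 (1 - \eps w_1) b'.
\end{align*}
For $\eps = 0$ the four fast equations are solved by $w_1 = \xi_-$, $w_2 = -\N_2 \Phi$ and $b = b' = 0$, and the slow equations become \eqref{f:flat}. The Jacobian in $(w_1,w_2)$ is $\left( \begin{smallmatrix} \N_2^2 \Phi & 1 \\ 1 & 0 \end{smallmatrix} \right)$, which is symmetric and invertible. So Lemma \ref{l:persist}(2) applies. The resulting map depends only on $\xi_\pm$, which are affine functions of $u$ and $(b'')^2$.
\end{proof}

\subsection{Potentials from fast vertices}

\begin{thm} \label{t:networks} Some separated geometric network realizes $V$. It does so through a smooth function of $\mathsf I$, on whose domain some $b_j$ is positive.
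\end{thm}
\begin{proof} We start from \eqref{f:potential}, and fix $R$ so that $|u| < R$ on its invariant manifold. Let $p \in \R^{\cJ}$ range over the vectors with $p_j \geq 0$ and $\sum p_j = 1$, and let $\ell > 2R$. We claim that the functions $(\ell - 2 \IP{p,u})^{3/2}$ span a dense subspace of $C^{r+1}(\{|u| \leq R\})$. Indeed, expand in powers of $1/\ell$. No binomial coefficient $\binom{3/2}{k}$ is zero, so a continuous functional which kills these functions kills every $\IP{p,u}^k$. Comparing coefficients in $p$, it kills all polynomials and hence vanishes. By Lemma \ref{l:persist}(1) we may therefore assume that
\begin{align*}
\Psi = \tfrac13 \sum_j n_j u_j^3 - \tfrac23 \sum_{a \in \cA} \varsigma_a \theta_a \left( \ell_a - 2 \IP{p_a,u} \right)^{3/2}
\end{align*}
for a finite set $\cA$, signs $\varsigma_a$ and constants $\theta_a > 0$. Then \eqref{f:potential} reads
\begin{align} \label{f:ridge}
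\dot\zeta_j = \zeta_j^2 + \sum_a \frac{2 \theta_a p_{aj}}{n_j}\, \varsigma_a \sqrt{\ell_a - 2 \IP{p_a,u}}.
\end{align}

For the moment we allow a real constant $c_j$ to be added to the equation for $\zeta_j$ in \eqref{f:network}. Choose
\begin{align*}
n_a = \eps^3 \theta_a, \qquad k_{aj} = 2 \eps \theta_a p_{aj}, \qquad c_a = \eps^{-4} - \eps^{-2} \ell_a, \qquad c_j = - \frac{1}{\eps^2 n_j} \sum_a k_{aj},
\end{align*}
and substitute $v_a = \eps^{-2} + \eps^{-1} w_a$. This gives
\begin{align*}
\dot\zeta_j = \zeta_j^2 + \sum_a \frac{2 \theta_a p_{aj}}{n_j} (w_a - \eps u_j), \qquad \eps \dot w_a = w_a^2 - \ell_a + 2 \IP{p_a,u}.
\end{align*}
On the branch $w_a = \varsigma_a \sqrt{\ell_a - 2\IP{p_a,u}}$ the slow equation is \eqref{f:ridge}, and the fast eigenvalues are $2 w_a \neq 0$. So this system realizes $V$ for some small $\eps$, which we now fix.

Next we replace each constant $c_j$ by a new vertex in $\cA$. Given a new small parameter $\eps'$, this vertex has weight $1$ and source $-(\eps')^{-2}$, and is coupled only to $j$, with strength $\eps' n_j |c_j|$. Writing its variable as $w/\eps'$, we have $\eps' \dot w = w^2 - 1 + O(\eps')$, and the vertex contributes $|c_j| (w - \eps' u_j)$ to $\dot\zeta_j$. We apply Lemma \ref{l:persist}(2) on the branch $w = \pm 1$ with the sign of $c_j$. This gives a network which realizes $V$, and by Lemmas \ref{l:dense} and \ref{l:persist}(1) we may take it to be separated and geometric. None of these steps changes the map to $\Sigma$, which is still the one in Lemma \ref{l:potential}.
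\end{proof}

\section{Proofs of the main results}

In this section we combine the reduction of \S \ref{s:reduction} with the networks of \S \ref{s:networks}.

\begin{proof}[Proof of Theorem \ref{t:main}] Take the network of Theorem \ref{t:networks}, with its map $\varpi$ and invariant manifold $\Lambda$, and apply Theorem \ref{t:reduction} on a ball containing $\Lambda$ in its interior. Let $\mu$ be small and rational, and let $P$ be the bundle determined by $\mu$ and $\nu = \mu^2$. By Lemma \ref{l:persist}(1), $X_\mu$ realizes $V$ through $\varpi$ on a manifold $\Lambda_\mu$, which tends to $\Lambda$ in $C^r$ as $\mu \to 0$. Put $V' = \varpi_* (X_\mu|_{\Lambda_\mu})$ and $\tau = \mu^2$. For $z \in \Lambda_\mu$ and $p = \varpi(z)$, let $(g_p, H_p)$ be the pair \eqref{f:ansatz} defined by $U_{\mu,z}$.

These pairs obey uniform $C^\infty$ bounds and vary continuously in $W^{6,2}$, hence also in $C^\infty$. The forms $H_p$ are exact. They are nonzero because $\mu^{-2} h_j \to b_j\, dY$ and some $b_j$ is positive on $\Lambda$. Item (1) follows from Theorem \ref{t:reduction}(2) and Lemma \ref{l:system}.

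Suppose $(g_p,H_p)$ is diffeomorphic to $\lambda (g_{p'},H_{p'})$. The solutions starting at these two pairs become extinct at times $1$ and $\lambda$, so uniqueness of solutions on closed manifolds \cite[Theorem 1.1]{SSV} gives $\lambda = 1$. By Proposition \ref{p:invariants} the corresponding points of $\Lambda_\mu$ have the same image under $\mathsf I_\mu$. Now $\mathsf I|_\Lambda$ is an embedding, because the diffeomorphism $\varpi|_\Lambda$ factors through it. Embeddings of a closed manifold are open in $C^1$, so $\mathsf I_\mu|_{\Lambda_\mu}$ is injective for small $\mu$. Hence $p = p'$, which proves item (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:chaos}] Let $V$ generate the geodesic flow on the unit tangent bundle $\Sigma$ of a closed hyperbolic surface. For $\delta$ small, $V'$ is Anosov and orbit equivalent to $V$ \cite{Anosov}. It therefore has no zeros and has positive topological entropy, and there is a point $p$ whose $\omega$-limit set is $\Sigma$. Consider the solution starting at $(g_p,H_p)$. Its parabolic rescaling by $(1-t_k)^{-1}$ about the singular time is diffeomorphic to the solution through $(g_{p(t_k)}, H_{p(t_k)})$. So the blowup limits are exactly the solutions through the pairs $(g_{p'},H_{p'})$, $p' \in \Sigma$, and rescaling acts on them by the flow of $\tau V'$. By Theorem \ref{t:main}(2) none is self-similar, and two are equivalent only if they lie on the same orbit.
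\end{proof}

\begin{proof}[Proof of Theorem \ref{t:soliton}] Take one vertex of each kind, with $m_a = m_j = 1$, $q_j = 1$, $\Omega = 0$ and $\mu = 1/l$ for a large integer $l$. Then $P$ is the product of $M$ with the circle bundle over $S^2 \times S^2$ of Euler class $(l,1)$, which is diffeomorphic to $S^2 \times S^3$ \cite{WZ}. The network is
\begin{align*}
\dot u = u^2 - b^2 + \tfrac14 (v - u), \qquad \dot b = 2ub, \qquad \dot v = v^2 + \tfrac16 (u - v).
\end{align*}
It vanishes at $(u,b,v) = (0, 1/\sqrt{24}, 1/6)$, where its Jacobian determinant is $1/36$. So for all large $l$ the field $X_\mu$ has a nearby zero, which gives a stationary solution of \eqref{f:gauged}. The one-form $g(W,\cdot)$ is even, hence exact, so $\N \rho - W = \N \psi$ for a function $\psi$ on $M$. By Lemma \ref{l:system} the triple $(\bg, H, \psi)$ solves \eqref{f:soliton}. Finally, $l^2 \sup |H|$ tends to a positive limit. Hence $H \not\equiv 0$, and infinitely many of these solitons are distinct.
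\end{proof}

\section{Remarks and further questions}

\begin{rmk}[Compact gradient solitons] \label{r:LiYe} Let $\|\cdot\|$ denote the full tensor norm, so that $\|\alpha\|^2 = k!\, |\alpha|^2$ on $k$-forms, and let $\beta = d^* H + i_{\N \psi} H$. On a compact solution of \eqref{f:soliton}, the variation formula for the shrinking entropy gives the first of the identities
\begin{align*}
\int_P \left( \tfrac12 \|\beta\|^2 - \tfrac16 \|H\|^2 \right) e^{-\psi} dV = 0, \qquad \int_P \left( |\beta|^2 - |H|^2 \right) e^{-\psi} dV = 0,
\end{align*}
and pairing $d\beta = H$ with $H$ gives the second. In \cite[\S 3]{LiYe} both are read in the same norm, which forces $H = 0$. They are in fact the same identity, so together they place no restriction on $H$. The noncompact soliton of \cite{LiYe} is not affected by this.
\end{rmk}

\begin{rmk}[Entropy and the dilaton] Suppose a continuous functional of $(g,H)$ is invariant under diffeomorphisms and scaling, and is monotone along \eqref{f:GRF}. Then it is constant on $\omega$-limit sets, and so on the entire chaotic family in Corollary \ref{c:chaos}. Thus no such functional can single out a class of singularity models with simple dynamics.

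The dilaton bound discussed in \cite[\S 10]{SSV} also fails along every solution in Theorem \ref{t:main}, although $H$ is exact. The dilaton flow $(\del_t - \Delta) \varphi = \frac16 \|H\|^2$ is scale invariant. By the strong maximum principle and the compactness of $\Sigma$, the minimum of $\varphi$ increases by a definite amount each time $1-t$ is halved. Hence $\min \varphi \geq - c \log(1-t) - C$ for some $c > 0$.
\end{rmk}

\begin{rmk}[Ricci flow] If $V$ is the gradient of a function for a Riemannian metric on $\Sigma$, then Theorem \ref{t:main} holds with $H_p = 0$ instead. Indeed, Nash's embedding theorem and the proof of Lemma \ref{l:flat} realize $V$ by a Euclidean gradient system, which is \eqref{f:potential} with $n_j = 1$ and $b_j = 0$. The rest of the proof is unchanged once the variables $b_j$, $h_0$ and $h_i$ are deleted. So Ricci flow already realizes all gradient vector fields, and it is the three-form which produces everything else.
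\end{rmk}

\begin{ques} Our proof gives no bound on the dimension of $P$. Is there a fixed dimension in which Theorem \ref{t:main} holds for all $V$? In the other direction, it is natural to ask whether Type I singularities in dimensions three and four are always modeled on solitons, and what the lowest dimension of a compact gradient shrinking soliton with $H \not\equiv 0$ is.
\end{ques}

\begin{ques} The solutions constructed here are close to products, and so are unstable. Can a chaotic singularity occur for an open set of initial data? It would also be interesting to know whether any of this behavior occurs for pluriclosed flow, where bounds on the dilaton are available under cohomological hypotheses (cf.\ \cite{GRFbook, LiYe}).
\end{ques}

\end{document}
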